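\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\cvd}{\ \rule{0.5em}{0.5em}\medskip}

\title{\bf Singular and infinite points of the causal boundary:\\ a timelike Penrose theorem and the area of causal horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The future causal boundary $\hat\partial V$ of a spacetime $V$ has two kinds of points. Those reached by a timelike curve of infinite length lie {\em at infinity}, and the others are {\em singular}. The classical consequences of the null energy condition control the affine parameter of null geodesics, and they do not tell one kind from the other.

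We prove that, when $V$ is globally hyperbolic and satisfies the null energy condition, a point of $\hat\partial V$ is singular as soon as its horizon contracts somewhere. The proof averages a family of Fermat-type functions, whose rate of change is bounded below by means of the area of the observer's celestial sphere.

There are three consequences: (1) the hypotheses of Penrose's singularity theorem, with no addition, imply that $V$ is future {\em timelike} geodesically incomplete, (2) the horizon of any family of observers with infinite proper time has non-decreasing area, with no assumption of conformal infinity or of completeness of the generators, and (3) a trapped surface is seen by all the members of a connected family of points at infinity, or by none.
\end{abstract}

\tableofcontents

\section{Introduction}

A boundary for a spacetime $V$ should show where $V$ is singular and where it is infinite. In the {\em causal boundary} ({\em c-boundary}) of Geroch, Kronheimer and Penrose \cite{GKP}, a future ideal point is a terminal indecomposable past set, or TIP: the past $P=I^-[\gamma]$ of a future-inextendible timelike curve. Flores, Herrera and S\'anchez revised the foundations of this construction in \cite{FHS0}, and in \cite{FHS} they computed it for all the standard stationary spacetimes by means of Busemann functions (see \cite{GOP} for a recent computation in Schwarzschild spacetime). The boundary obtained in \cite{FHS} splits into a Cauchy part, at finite distance, and an asymptotic part. For a general spacetime there is a similar splitting, due to Penrose \cite{Pe79}: $P$ lies {\em at infinity} if $\gamma$ can be chosen of infinite length, and $P$ is {\em singular} otherwise. Without symmetries one cannot hope to compute the boundary, but one can ask what the energy conditions say about this splitting.

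The two main theorems based on the {\em null energy condition},
\begin{equation}\tag{NEC}
{\rm Ric}(k,k)\geq 0\quad\hbox{for every null vector } k,
\end{equation}
do not answer this question. Penrose's theorem \cite{Pe65} produces an incomplete {\em null} geodesic from a trapped surface. It does not say that the corresponding ideal point is singular, nor that any massive particle has a finite history. This does not follow formally, because null and timelike completeness are independent \cite{Ge,BEE}. In fact, the maximal Reissner--Nordstr\"om spacetime satisfies (NEC), contains trapped surfaces and is timelike complete. The theorem of Hawking and Penrose \cite{HP} needs more hypotheses and does not specify the causal character of the incomplete geodesic. Hawking's theorems \cite{HE} do give timelike incompleteness, but they need the timelike convergence condition and an assumption on a whole hypersurface. For compact Cauchy hypersurfaces, and again under timelike convergence, the passage from causal to timelike incompleteness is part of Bartnik's splitting problem; see \cite{MO,Mi26} for recent work, which will not be used here.

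Hawking's area theorem \cite{Ha,HE} has a parallel limitation. Its general versions, due to Chru\'sciel, Delay, Galloway and Howard \cite{CDGH} (see also \cite{Mi15}), assume either that the generators of the horizon are complete or that there is a suitably regular conformal infinity. Jacobson and Parentani \cite{JP} argued that the laws of black hole mechanics should hold for every {\em causal horizon}, that is, for the boundary of the past of any timelike curve of infinite length. These are exactly the boundaries of the TIPs at infinity.

We solve both problems for globally hyperbolic spacetimes. After the preliminaries in Section \ref{s2}, the article proceeds in four steps.
\smallskip

{\em Section \ref{s3}}. To each past set $P$ we attach a Busemann-type function, its {\em lifetime} $\tau_P$. A TIP is singular if and only if $\tau_P$ is finite at one of its points. In that case it contains maximizing timelike geodesics which are future incomplete (Theorem \ref{tray}). No curvature condition is needed here.
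\smallskip

{\em Section \ref{s4}}. This section contains the main estimate (Theorem \ref{tlife}): under (NEC), $\tau_P$ is finite, and even tends to zero, near any point where $P$ is touched from outside by a contracting surface. Since (NEC) gives no bound for the Ricci curvature in timelike directions, no timelike focusing argument is available. We use light signals only, as follows.

(a) The contracting surface is tilted, giving a family of wave fronts which depends on a parameter $y\in\R^m$, where $m=\dim V-2$. For each $y$, a Fermat-type function $U_y$ records the last front that an event has received. It is bounded on the relevant part of $P$.

(b) Along an observer, $U_y$ decreases at least as fast as the frequency $\omega$ with which the front is received. For a single $y$, this frequency may be arbitrarily small.

(c) Since the fronts contract, the set of parameters with $\omega\leq\omega_0$ has measure at most a constant times $\omega_0^m$ times the area of the unit sphere. So the {\em average} of the $U_y$ decreases at a definite rate along every observer, and this bounds proper time.

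Step (c) combines Etherington's reciprocity law \cite{Et} with the Alexandrov--Bakelman--Pucci method, in the form used by Cabr\'e \cite{Ca} and Brendle \cite{Br} under Riemannian curvature bounds. Step (b) and the averaging produce a steep function in the sense of M\"uller and S\'anchez \cite{MS}, up to regularity.
\smallskip

{\em Section \ref{s5}}. The estimate is applied to trapped surfaces. Hypothesis (A) below is Penrose's, and (B) is its usual one-sided variant \cite{Ga,AMS}.

\begin{theorem}\label{tA}
Let $(V,g)$ be a globally hyperbolic spacetime of dimension at least three which satisfies {\rm (NEC)}. Let $S$ be a non-empty compact spacelike submanifold of codimension two, without boundary. Assume one of the following:
\begin{itemize}
\item[(A)] $S$ is trapped and the Cauchy hypersurfaces of $V$ are non-compact.
\item[(B)] $S$ bounds a domain $D$ of a Cauchy hypersurface $\Sigma$, the set $\Sigma\setminus D$ is non-compact, and the future null normal pointing out of $D$ has negative expansion.
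\end{itemize}
Then:
\begin{enumerate}
\item {\em C-boundary}. There is a future-inextendible null geodesic $\eta$ starting at $S$ such that $I^-[\eta]$ is a singular point of $\hat\partial V$.
\item {\em Geodesics}. $V$ is future timelike geodesically incomplete. More precisely, for each neighborhood $W$ of $S$ and each $\varepsilon>0$, there is a future-inextendible maximizing timelike geodesic which starts in $W$, is contained in $I^-[\eta]$ and has length less than $\varepsilon$.
\end{enumerate}
\end{theorem}

{\em Section \ref{s6}}. The same estimate is applied to the points at infinity. The {\em horizon} $H(P)$ of a past set $P$ is its topological boundary in $V$.

\begin{theorem}\label{tB}
Let $(V,g)$ be a globally hyperbolic spacetime of dimension $m+2\geq3$ which satisfies {\rm (NEC)}, and let $P$ be any union of TIPs at infinity.
\begin{enumerate}
\item {\em Expansion}. Let $S$ be a spacelike submanifold of codimension two which is disjoint from $P$. Then $S$ has non-negative expansion along every generator of $H(P)$ which starts at a point of $S$.
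\item {\em Area}. If $\Sigma_1$ and $\Sigma_2\subset I^+(\Sigma_1)$ are Cauchy hypersurfaces, then
\[
{\rm Area}\,(H(P)\cap\Sigma_1)\leq {\rm Area}\,(H(P)\cap\Sigma_2),
\]
where {\rm Area} is the $m$-dimensional Hausdorff measure of the induced metric.
\item {\em Visibility}. Let $S$ be a compact trapped surface, and let ${\cal I}$ be a set of TIPs at infinity which is connected for the closed limit topology (Definition \ref{dclt}). If one element of ${\cal I}$ is disjoint from $S$, then all of them are.
\end{enumerate}
\end{theorem}

\begin{remark}{\em
Maximal Cauchy developments are globally hyperbolic, and (NEC) does not see the cosmological constant. So both theorems apply to the Cauchy problem in vacuum with any $\Lambda$, as well as with Maxwell fields, Vlasov matter or a minimally coupled scalar field with any potential. As far as we know, they are new even in four-dimensional vacuum. Theorem \ref{tA} does not assert that curvature blows up, nor that the incomplete geodesics form an open set.}
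\end{remark}

\section{Preliminaries}\label{s2}

\subsection{Spacetimes and c-boundaries}

Our references for causality are \cite{BEE,HE,ON}.

\begin{convention}{\em
From now on, $(V,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $m+2\geq3$ and signature $(-,+,\dots,+)$. Causal curves and vectors are future-directed, and curves are piecewise smooth. Cauchy hypersurfaces are smooth and spacelike. They are connected and acausal, and there is one through each point \cite{BS}. Condition (NEC) is assumed only when stated.}
\end{convention}

The time separation $d$ is finite and continuous. If $x\ll q$, then $d(x,q)$ is the length of some timelike geodesic from $x$ to $q$. A future-inextendible causal curve eventually leaves every compact set. A {\em timelike ray} is a future-inextendible timelike geodesic which realizes $d$ between any two of its points.

Given a Cauchy hypersurface $\Sigma$, let $\pi:V\to\Sigma$ be the projection along a timelike vector field which is normal to $\Sigma$. If $\eta$ is a causal curve with $\eta(0)\in\Sigma$, then the initial velocity of $\pi\circ\eta$ is the tangential part of $\eta'(0)$, and
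\begin{equation}\label{eproj}
\pi(\eta(\lambda))\ll\eta(\lambda)\qquad\hbox{for all }\lambda>0 .
\end{equation}

A {\em past set} is a non-empty set $P$ with $P=I^-[P]$. It is open, it contains $J^-(q)$ for $q\in P$, and it contains $I^-(q)$ for $q\in\overline P$. Its horizon $H(P)=\overline P\setminus P$, if non-empty, is a closed achronal topological hypersurface. The future c-boundary $\hat\partial V$ is the set of TIPs. The past of any future-inextendible causal curve is a TIP \cite{GKP}.

\begin{lemma}\label{lgen}
If $P$ is a union of TIPs, then each $p\in H(P)$ is the initial point of a future-inextendible null geodesic contained in $H(P)$. Such a geodesic is called a {\em generator}.
\end{lemma}
{\it Proof.} Take $p_j\in P$ with $p_j\to p$, and future-inextendible timelike curves in $P$ starting at $p_j$. A limit curve starts at $p$, is future-inextendible and lies in $\overline P$. It does not meet $P$, because $p\notin P$. Hence it lies in the achronal set $H(P)$, and so it is a null geodesic up to parametrization. \cvd

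\subsection{Null expansions}

Let $S$ be a spacelike submanifold of codimension two and $L$ a null normal field. The bilinear form $g(\nabla_XL,Y)$ on $TS$ is symmetric, and its trace is the {\em expansion} of $S$ along $L$. Its value at $x$ depends only on $S$ and $L(x)$. We call $S$ {\em trapped} if the expansion is negative along all its (future-directed) null normals.

Let $f$ be a smooth function without critical points on an open subset of a Cauchy hypersurface $\Sigma$. There is a unique null vector field $L[f]$ along this subset such that
\begin{equation}\label{eL}
g(L[f],X)=df(X)\qquad\hbox{for all }X\in T\Sigma .
\end{equation}
The null normals of the level sets of $f$ are the positive multiples of $L[f]$ and $L[-f]$. We write $\theta[f]$ for the expansion of these level sets along $L[f]$. It depends continuously on the 2-jet of $f$.

Let $\eta(\lambda)=\exp_x(\lambda L(x))$, with $x\in S$. For $X\in T_xS$, let $I_X$ be the Jacobi field along $\eta$ with $I_X(0)=X$ and $I_X'(0)=\nabla_XL$. Both $I_X$ and $I_X'$ are orthogonal to $\eta'$. So we have linear maps between Euclidean spaces of dimension $m$,
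\[
A(\lambda):T_xS\longrightarrow \eta'(\lambda)^\perp/\R\eta'(\lambda),\qquad X\longmapsto [I_X(\lambda)],
\]
and $A(0)$ is an isometry. The focal points of $S$ along $\eta$ are the zeros of $\det A$.

\begin{lemma}\label{lfoc}
Let $\eta:[0,\ell]\to V$ be a causal curve starting at $S$ with $\eta(\ell)\notin I^+(S)$. Then, suitably parametrized, $\eta$ is a null geodesic normal to $S$, with no focal points before $\eta(\ell)$. If {\rm (NEC)} holds and the expansion of $S$ along $\eta'(0)$ is non-positive, then $|\det A(\ell)|\leq1$.
\end{lemma}
{\it Proof.} The first assertion is \cite[Th. 10.51]{ON}. On $[0,\ell)$, the function $\vartheta=(\log|\det A|)'$ satisfies Raychaudhuri's inequality $\vartheta'\leq-\vartheta^2/m-{\rm Ric}(\eta',\eta')\leq0$. Since $\vartheta(0)$ is the expansion, $\vartheta\leq0$ and $|\det A|$ is non-increasing. \cvd

\section{Singular points of the c-boundary}\label{s3}

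\subsection{The lifetime of a past set}

\begin{definition}
A TIP $P$ lies {\em at infinity} if $P=I^-[\gamma]$ for some future-inextendible timelike curve $\gamma:[0,b)\to V$ of infinite length. Otherwise $P$ is {\em singular}. The {\em lifetime} of a past set $P$ is the function
\[
\tau_P:P\to(0,\infty],\qquad \tau_P(x)=\sup_{q\in P}d(x,q).
\]
\end{definition}

\begin{lemma}\label{linf}
A TIP $P$ lies at infinity if and only if $\tau_P\equiv\infty$.
\end{lemma}
{\it Proof.} Suppose that $P=I^-[\gamma]$ and $\gamma$ has infinite length. Each $x\in P$ satisfies $x\ll\gamma(s)$ for some $s$. Then $d(x,\gamma(s'))\geq{\rm length}(\gamma|_{[s,s']})$, which diverges as $s'\to b$.

Conversely, suppose that $\tau_P\equiv\infty$, and write $P=I^-[\gamma]$ with $\gamma$ timelike. Every $q\in P$ is in the past of all the late points of $\gamma$, so $d(x,\gamma(s))\to\infty$ as $s\to b$, for each $x\in P$. Choose $s_j\nearrow b$ with $d(\gamma(s_j),\gamma(s_{j+1}))>1$, and join consecutive points by maximizing geodesics. The resulting curve has infinite length and its past is $P$. \cvd

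\begin{example}{\em
Let $V=\R\times M$ with metric $-dt^2+g_0$, where $g_0$ is Riemannian with distance $d_0$. (For this example, $g_0$ may be incomplete.) By \cite{FHS}, the TIPs are the sets $\{t<b_c(x)\}$, where $b_c(x)=\lim_{s\to\Omega}(s-d_0(x,c(s)))$ is the Busemann function of a curve $c:[\alpha,\Omega)\to M$ of speed less than one. For chronologically related points,
\[
d\big((t,x),(s,c(s))\big)^2=\big(s-t-d_0(x,c(s))\big)\big(s-t+d_0(x,c(s))\big).
\]
The first factor tends to $b_c(x)-t>0$. So $\tau_P$ is finite exactly when $\Omega<\infty$. The singular TIPs are those which come from the Cauchy boundary of $M$.}
\end{example}

\subsection{Singular points and timelike rays}

The natural way to find a geodesic in a singular TIP is to take a limit of maximizing segments. The difficulty is that the limit may be null. We avoid this by perturbing the maximization problem, as in the smooth variational principles \cite{BP}. Arguments of this type under additional hypotheses (compact Cauchy hypersurfaces, or spacelike $\hat\partial V$) appear in \cite[Th. 5]{GG}.

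\begin{theorem}\label{tray}
Let $P$ be a TIP, and let $x\in P$ satisfy $\tau_P(x)<\infty$. Then each non-empty open set $O\subset I^+(x)\cap P$ contains the initial point of a timelike ray which lies in $P$ and has length at most $\tau_P(x)$.

Consequently, $\hat\partial V$ has a singular point if and only if $V$ contains a timelike ray of finite length.
\end{theorem}
{\it Proof.} Take $x_0\in O$, a Cauchy hypersurface $\Sigma$ through $x_0$, and a closed coordinate ball $B\subset O\cap\Sigma$ centered at $x_0$. Choose a smooth function $\phi\geq0$ on $B$ with $\phi(x_0)=0$ and $\phi>\tau_P(x)$ on $\partial B$. Let $q_j\in P\cap I^+(x_0)$ be a sequence which leaves every compact set; it can be taken along a timelike curve whose past is $P$.

Let $x_j$ be a maximum point of $d(\cdot,q_j)-\phi$ on $B$. The maximum is at least $d(x_0,q_j)>0$, and $d(\cdot,q_j)\leq d(x,q_j)\leq\tau_P(x)$ on $B$. Therefore $x_j$ is interior to $B$, and $\ell_j=d(x_j,q_j)$ belongs to $(0,\tau_P(x)]$.

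Let $\sigma_j:[0,\ell_j]\to V$ be a maximizing unit geodesic from $x_j$ to $q_j$. Vary it by moving its initial point in $B$ and keeping $q_j$ fixed. The length minus the value of $\phi$ at the initial point is maximal at $\sigma_j$. So the first variation formula gives
\[
g(\sigma_j'(0),X)=d\phi(X)\qquad\hbox{for all }X\in T_{x_j}\Sigma .
\]
Thus the unit timelike vectors $\sigma_j'(0)$ have bounded tangential parts, and they stay in a compact set. Up to a subsequence, $\sigma_j'(0)$ converges to a unit timelike vector $v$ based in $B$, and $\ell_j\to\ell\leq\tau_P(x)$.

Let $\sigma:[0,a)\to V$ be the future-inextendible geodesic with $\sigma'(0)=v$. If $a>\ell$, then $q_j\to\sigma(\ell)$, which is impossible. Hence $a\leq\ell$. For $t<a$ we have $\sigma_j(t)\to\sigma(t)$, so $d(\sigma(0),\sigma(t))=t$ and $\sigma(t)\in\overline P$. As $\sigma$ is timelike and has no last point, it lies in $P$.

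For the last assertion, use Lemma \ref{linf}. A singular TIP contains a ray of finite length by the first part. Conversely, if $\sigma$ is a ray of finite length $a$ and $P=I^-[\sigma]$, then $\tau_P(\sigma(0))=a$. \cvd

\section{The lifetime near a contracting surface}\label{s4}

Condition (NEC) is assumed throughout this section. Our objective is the following estimate.

\begin{theorem}\label{tlife}
Let $P$ be a past set, $\Sigma$ a Cauchy hypersurface and $p\in\Sigma$. Let $f$ be a smooth function on a neighborhood of $p$ in $\Sigma$ such that
\[
f(p)=0,\qquad df_p\neq0,\qquad \theta[f](p)<0,
\]
and such that $f\geq0$ at the points of $P$. Then there is a constant $C$ with
\[
\tau_P(x_0)\leq C\,{\rm dist}_\Sigma(x_0,p)^{1/2}
\]
for all $x_0\in P\cap\Sigma$ close enough to $p$.
\end{theorem}

\subsection{Fermat-type functions}

Choose $z=(z_1,\dots,z_m)$ so that $(z,f)$ is a chart of $\Sigma$ centered at $p$. Fix $\epsilon\in(0,1)$ so small that $r=f+\epsilon|z|^2$ still satisfies $\theta[r](p)<0$. From now on we use the chart $(z,r)$. For $y\in\R^m$, put
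\[
f_y=r-y\cdot z,\qquad L_y=L[f_y].
\]
There are $a,\rho_0\in(0,1)$ such that the cylinder $Z=\{|z|\leq a,\ |r|\leq a\}$ is a compact subset of the chart and
\begin{equation}\label{eZ}
\theta[f_y]<0\ \hbox{ on $Z$ for }|y|\leq\rho_0,\qquad r\geq\epsilon|z|^2\ \hbox{ on }P\cap Z .
\end{equation}
The map $dz:\ker df_y\to\R^m$ is an isomorphism. By compactness there is $K>0$ such that, with respect to the metric of $\Sigma$,
\begin{equation}\label{eK}
\big|\det(dz|_{\ker df_y})\big|\geq 1/K\qquad\hbox{on $Z$, for }|y|\leq\rho_0 .
\end{equation}

Observe that $p\notin P$, since $P$ is open and $f$ changes sign at $p$. Fix $x_0\in P\cap Z$ and define $\rho>0$ by $\rho^2=\max\{|z(x_0)|,|r(x_0)|\}$. We take $x_0$ so close to $p$ that
\begin{equation}\label{erho}
\rho\leq\rho_0,\qquad \kappa\rho^2<\frac{\epsilon a^2}{2},\qquad\hbox{where }\kappa=2+\frac1{2\epsilon}.
\end{equation}
Let $Y=\{y\in\R^m:|y|\leq\rho\}$. For $y\in Y$ we have $f_y(x_0)\leq2\rho^2$ and, by (\ref{eZ}),
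\begin{equation}\label{elow}
f_y\ \geq\ \frac r2+\frac\epsilon2|z|^2-\rho|z|\ \geq\ \frac r2-\frac{\rho^2}{2\epsilon}\qquad\hbox{on }P\cap Z .
\end{equation}

For $y\in Y$ and $q\in P\cap I^+(x_0)$, define
\[
U_y(q)=\min\{f_y(x):x\in Z\cap J^-(q)\}.
\]
The set $Z\cap J^-(q)$ is compact, contains $x_0$ and is contained in $P$. Therefore
\begin{equation}\label{erange}
-\frac{\rho^2}{2\epsilon}\leq U_y(q)\leq2\rho^2 .
\end{equation}
The function $U_y(q)$ is continuous in $y$, and it is non-increasing as $q$ moves along a causal curve.

\begin{lemma}\label{lsig}
Suppose that the minimum $U_y(q)$ is attained at $x$. Then $x$ is interior to $Z$, and the null geodesic $\eta(\lambda)=\exp_x(\lambda L_y(x))$ reaches $q$ at some $\ell>0$. Moreover, the level set $S$ of $f_y$ through $x$ satisfies $|\det A(\ell)|\leq1$ along $\eta$.
\end{lemma}
{\it Proof.} By (\ref{eZ}), $r\geq\epsilon a^2$ on $P\cap\partial Z$. So (\ref{elow}) and (\ref{erho}) give $f_y>2\rho^2$ on this set, and $x$ is interior by (\ref{erange}).

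Take $S$ inside the interior of $Z$. Since $I^-(q)$ is open and $df_y\neq0$, the minimality of $f_y(x)$ implies that $I^-(q)$ does not meet $S$. On the other hand, $x\in J^-(q)$ and $x\neq q$. By Lemma \ref{lfoc}, $x$ is joined to $q$ by a null geodesic $\eta$ normal to $S$. After rescaling, $\eta'(0)$ is $L[f_y]$ or $L[-f_y]$. In the second case, (\ref{eproj}) would give points $\pi(\eta(\lambda))\in Z\cap I^-(q)$ with $f_y<f_y(x)$. Hence $\eta'(0)=L_y(x)$. The last assertion follows from (\ref{eZ}) and Lemma \ref{lfoc}. \cvd

\begin{definition}
A geodesic $\eta$ as in Lemma \ref{lsig} is a {\em $y$-signal} to $q$. Its {\em frequency} with respect to a unit timelike vector $u\in T_qV$ is $\omega=-g(\eta'(\ell),u)>0$.
\end{definition}

For each $y\in Y$ there is at least one $y$-signal to $q$. We will not need uniqueness, nor any differentiability of $U_y$.

\begin{lemma}\label{lvar}
Let $\gamma$ be a smooth unit timelike curve in $P\cap I^+(x_0)$. If some $y$-signal to $\gamma(s)$ has frequency $\omega$ with respect to $\gamma'(s)$, then
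\[
\liminf_{h\searrow0}\frac{U_y(\gamma(s))-U_y(\gamma(s+h))}{h}\geq\omega .
\]
\end{lemma}
{\it Proof.} Let $\eta:[0,\ell]\to V$ be the signal, $x=\eta(0)$ and $0<\omega_1<\omega$. Choose $X\in T_x\Sigma$ with $df_y(X)=-\omega_1$. Let $X(\lambda)$ and $u(\lambda)$ be the parallel fields along $\eta$ with $X(0)=X$ and $u(\ell)=\gamma'(s)$, and put
\[
E(\lambda)=(1-\lambda/\ell)\,X(\lambda)+(\lambda/\ell)\,u(\lambda).
\]
By (\ref{eL}), $g(E',\eta')=(\omega_1-\omega)/\ell<0$.

Take a smooth variation $\eta_h$ of $\eta$ with variation field $E$, such that $\eta_h(0)\in\Sigma$ and $\eta_h(\ell)=\gamma(s+h)$. At $h=0$ we have $\partial_h\,g(\eta_h',\eta_h')=2g(E',\eta')<0$, so $\eta_h$ is timelike for small $h>0$. Since $x$ is interior to $Z$, it follows that
\[
U_y(\gamma(s+h))\leq f_y(\eta_h(0))=U_y(\gamma(s))-\omega_1h+o(h).
\]
Now let $\omega_1\nearrow\omega$. \cvd

\subsection{Few signals have low frequency}

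Let $\sigma_m$ be the area of the unit sphere of dimension $m$, and $\beta_m$ the volume of the unit ball of $\R^m$.

\begin{lemma}\label{lsky}
Let $q\in P\cap I^+(x_0)$, let $u\in T_qV$ be a unit timelike vector and let $\omega_0>0$. The set of those $y\in Y$ for which some $y$-signal to $q$ has frequency at most $\omega_0$ is contained in a measurable set of measure at most $K\sigma_m\omega_0^m$.
\end{lemma}
{\it Proof.} {\em A map on the celestial sphere.} The null vectors $k\in T_qV$ with $g(k,u)=-1$ form a unit round sphere ${\cal S}$. Its tangent space at $k$ is $\{k,u\}^\perp$, which projects isometrically onto $k^\perp/\R k$.

The geodesic with velocity $k$ at $q$ meets $\Sigma$ exactly once, and transversally, at a point $x(k)$ in the past of $q$. Let $\xi(k)\in T^*_{x(k)}\Sigma$ be the restriction to $\Sigma$ of the covector metrically equivalent to its velocity. Both $x(k)$ and $\xi(k)$ are smooth in $k$. Let ${\cal O}\subset{\cal S}$ be the open set on which $x(k)$ is interior to $Z$ and $\xi(k)(\partial_r)>0$. The equation
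\[
\omega(k)\,\xi(k)=dr-{\bf y}(k)\cdot dz
\]
defines smooth maps $\omega:{\cal O}\to(0,\infty)$ and ${\bf y}:{\cal O}\to\R^m$. By (\ref{eL}), the geodesic which starts at $x(k)$ with velocity $L_{{\bf y}(k)}$ reaches $q$, at some parameter $\ell(k)$, with velocity $\omega(k)k$.

If $\eta$ is a $y$-signal of frequency $\omega$, then $k=\eta'(\ell)/\omega$ belongs to ${\cal O}$, and ${\bf y}(k)=y$, $\omega(k)=\omega$. We claim that, at such a point $k$,
\begin{equation}\label{ejac}
|\det d{\bf y}_k|\leq K\omega^m .
\end{equation}
The lemma follows from this claim. In fact, the set in the statement is then contained in the image under ${\bf y}$ of the $\sigma$-compact set $\{k\in{\cal O}:|\det d{\bf y}_k|\leq K\omega_0^m\}$. By the area formula, this image has measure at most $K\omega_0^m\sigma_m$.
\smallskip

{\em Proof of (\ref{ejac}).} Let $x=\eta(0)$, and let $S$ be the level set of $f_y$ through $x$. Take $e\in T_k{\cal S}$ and a curve $k(t)$ in ${\cal O}$ with $k(0)=k$ and velocity $e$. Consider the variation of $\eta$ by null geodesics
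\[
\zeta(t,\lambda)=\exp_{x(k(t))}\big(\lambda L_{{\bf y}(k(t))}\big),
\]
and its Jacobi field $J=\partial_t\zeta|_{t=0}$. At $\lambda=\ell(k(t))$ we have $\zeta=q$ and $\partial_\lambda\zeta=\omega(k(t))k(t)$. Differentiating these identities, and using the geodesic equation for the second one, we get
\begin{equation}\label{eend}
J(\ell)\in\R k,\qquad J'(\ell)\in\omega e+\R k .
\end{equation}
All the geodesics of the variation are null, so $g(J,\eta')$ is constant. It vanishes by (\ref{eend}). Since $J(0)$ is tangent to $\Sigma$, (\ref{eL}) gives $df_y(J(0))=0$, that is, $J(0)\in T_xS$. Moreover,
\[
J'(0)=\nabla_{J(0)}L_y+\dot L,\qquad\hbox{where }\ \dot L=\frac{d}{dt}\Big|_{t=0}L_{{\bf y}(k(t))}(x).
\]
Differentiating (\ref{eL}) with respect to the parameter, $g(\dot L,X)=-d{\bf y}(e)\cdot dz(X)$ for all $X\in T_x\Sigma$.

For $X\in T_xS$, the Wronskian $g(I_X,J')-g(I_X',J)$ is constant along $\eta$. At $\lambda=0$, the terms which contain $\nabla L_y$ cancel by symmetry, and its value is $-d{\bf y}(e)\cdot dz(X)$. At $\lambda=\ell$, its value is $\omega\,g(I_X(\ell),e)$, by (\ref{eend}) and because $I_X$ and $I_X'$ are orthogonal to $\eta'$. Hence
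\[
d{\bf y}(e)\cdot dz(X)=-\omega\,g(I_X(\ell),e)\qquad\hbox{for all }e\in T_k{\cal S},\ X\in T_xS .
\]
Take the determinant of both sides in orthonormal bases of $T_k{\cal S}$ and $T_xS$:
\[
|\det d{\bf y}_k|\;\big|\det(dz|_{T_xS})\big|=\omega^m\,|\det A(\ell)| .
\]
Now (\ref{ejac}) follows from (\ref{eK}) and Lemma \ref{lsig}. \cvd

\subsection{Proof of Theorem \ref{tlife}}

Define $c>0$ by $K\sigma_mc^m=\beta_m/2$, and put $\omega_0=c\rho$. Let $q\in P$ with $T=d(x_0,q)>0$, and let $\gamma:[0,T]\to V$ be a maximizing unit geodesic from $x_0$ to $q$. For $s\in(0,T]$, the point $\gamma(s)$ belongs to $P\cap I^+(x_0)$, and we can consider the average
\[
\overline U(s)=\frac1{\beta_m\rho^m}\int_YU_y(\gamma(s))\,dy .
\]
This function is non-increasing. By (\ref{erange}), its oscillation is at most $\kappa\rho^2$.

Fix $s\in(0,T)$ and apply Lemma \ref{lsky} with $u=\gamma'(s)$. By the choice of $\omega_0$, there is a measurable subset of $Y$, of at least half its measure, on which every $y$-signal to $\gamma(s)$ has frequency greater than $\omega_0$. The difference quotients in Lemma \ref{lvar} are non-negative for all $y\in Y$. So that lemma and Fatou's lemma give
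\[
\liminf_{h\searrow0}\frac{\overline U(s)-\overline U(s+h)}h\geq\frac{\omega_0}2 .
\]
A monotone function is differentiable almost everywhere, and the integral of the absolute value of its derivative is at most its oscillation. Therefore $T\omega_0/2\leq\kappa\rho^2$, that is, $T\leq2\kappa\rho/c$.

The constants $\kappa$ and $c$ do not depend on $x_0$ or $q$, and $\rho^2$ is comparable to ${\rm dist}_\Sigma(x_0,p)$. Taking the supremum over $q\in P$ ends the proof. \cvd

\begin{remark}{\em
The exponent $1/2$ cannot be improved, as shown by the past of a point in Minkowski spacetime.}
\end{remark}

The applications use the estimate in the following form.

\begin{corollary}\label{csurf}
Let $P$ be a past set and $S$ a spacelike submanifold of codimension two which is disjoint from $P$. Let $\eta$ be a null geodesic which starts at $S$ and is contained in $\overline P$. Then $\eta$ is normal to $S$. If the expansion of $S$ along $\eta'(0)$ is negative, then for each neighborhood $W$ of $\eta(0)$ and each $\varepsilon>0$ there is $x\in W\cap P$ with $\tau_P(x)<\varepsilon$.
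\end{corollary}
{\it Proof.} As $P$ is a past set, it is disjoint from the open set $I^+(S)$, and so is $\overline P$. Thus $\eta$ is normal to $S$ by Lemma \ref{lfoc}.

Extend $\eta'(0)$ to a null normal field on $S$ near $\eta(0)$. For small values of the affine parameter, the corresponding geodesics sweep out a smooth null hypersurface $N$, whose expansion is negative near $\eta(0)$. Fix $p=\eta(\lambda_0)$ in the interior of $W$, with $\lambda_0>0$ small. Near $p$ we have $N\subset J^+(S)$, so the future side of $N$ lies in $I^+(S)$ and does not meet $P$.

Let $F$ be a defining function for $N$ near $p$ which is negative on the future side. Along $N$, the gradient of $F$ is null, future-directed and tangent to the generators. Let $\Sigma$ be a Cauchy hypersurface through $p$, and put $f=F|_\Sigma$. Then $f(p)=0$, $df_p\neq0$, and $f\geq0$ at the points of $P$. Moreover $L[f]=\nabla F$ on $N\cap\Sigma$, so $\theta[f](p)<0$.

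By (\ref{eproj}), the points $\pi(\eta(\lambda))$ with $\lambda>\lambda_0$ belong to $P\cap\Sigma$, and they converge to $p$ as $\lambda\searrow\lambda_0$. Apply Theorem \ref{tlife} to these points. \cvd

\section{Trapped surfaces and singular points}\label{s5}

\subsection{Proof of Theorem \ref{tA}}

The first step is the classical one in \cite{Pe65}, which we recall for completeness.

\begin{lemma}\label{leta}
Under (A) or (B), there is a future-inextendible null geodesic $\eta$ which starts at $S$, is normal to $S$ with negative expansion, and does not meet $I^+(S)$.
\end{lemma}
{\it Proof.} Put $G=S$ in case (A) and $G=\overline D$ in case (B). By global hyperbolicity $J^+(G)$ is closed. So $N=J^+(G)\setminus I^+(G)$ is the boundary of $I^+(G)$, a non-empty closed achronal topological hypersurface. The projection $\pi$ onto a Cauchy hypersurface $\Sigma$ (the given one, in case (B)) is injective on $N$. By invariance of domain, $\pi(N)$ is open in $\Sigma$.

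Put $N'=N$ in case (A) and $N'=N\setminus D$ in case (B). This is a closed set. If it were compact, then $\pi(N)$ would be closed, and so equal to $\Sigma$. Then $\Sigma$ in case (A), or $\Sigma\setminus D$ in case (B), would be the compact set $\pi(N')$, against the hypotheses. So there is a sequence $q_j\in N'\setminus S$ which leaves every compact set.

Each $q_j$ is the endpoint of a causal curve from $G$ which avoids $I^+(G)$. By Lemma \ref{lfoc}, and by (\ref{eproj}) in case (B), this curve is a null geodesic $\eta_j:[0,\lambda_j]\to V$ which starts at $S$, is normal to $S$ and, in case (B), points out of $D$. Normalize $\eta_j'(0)$ with an auxiliary Riemannian metric. Up to a subsequence, it converges to a null normal, along which the expansion is negative. Let $\eta:[0,b)\to V$ be the future-inextendible geodesic with this initial velocity. Since $q_j$ has no convergent subsequence, $\liminf\lambda_j\geq b$. Hence each $\eta(\lambda)$ is a limit of points $\eta_j(\lambda)\notin I^+(S)$, and it does not belong to $I^+(S)$. \cvd

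{\it Proof of Theorem \ref{tA}.} Let $\eta$ be as in Lemma \ref{leta}. The TIP $P=I^-[\eta]$ is disjoint from $S$, and $\eta\subset\overline P$. We may assume that $W$ is open. By Corollary \ref{csurf}, there is $x\in W\cap P$ with $\tau_P(x)<\varepsilon$.

{\em Point 1} follows from Lemma \ref{linf}.

{\em Point 2} follows from Theorem \ref{tray}, applied to the non-empty open set $O=W\cap I^+(x)\cap P$. \cvd

\subsection{Consequences and optimality}

Timelike incompleteness of a covering spacetime passes to the base. So the results obtained by applying Penrose's theorem to a covering, as in \cite{GL}, also hold for timelike geodesics. We state the version of the theorem of Gannon and Lee \cite{Ga,Lee}.

\begin{corollary}
Assume {\rm (NEC)} and $m\geq2$. Suppose that a Cauchy hypersurface $\Sigma$ contains a closed region $R$ diffeomorphic to $S^m\times[0,\infty)$, and that the boundary of $R$ has negative expansion along the null normal pointing out of $R$. (This holds for the exterior of a large sphere in an asymptotically flat end.) If $\Sigma$ is not simply connected, then $V$ is future timelike geodesically incomplete.
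\end{corollary}
{\it Proof.} The universal covering of $V$ is globally hyperbolic, and the universal covering $\tilde\Sigma$ of $\Sigma$ is a Cauchy hypersurface of it. Since $R$ is simply connected, its preimage consists of at least two disjoint closed copies of $R$. Let $D$ be the interior of one of them. Then $\tilde\Sigma\setminus D$ is non-compact, and case (B) of Theorem \ref{tA} applies. \cvd

\begin{remark}{\em
None of the hypotheses in case (A) can be omitted.

(1) {\em Global hyperbolicity}. The maximal extension of Reissner--Nordstr\"om spacetime, with charge $0<|Q|<M$, satisfies (NEC) and has trapped spheres between its horizons. It is null incomplete, but no timelike geodesic reaches its singularity \cite[Sect. 5.5]{HE}. In particular, the timelike conclusion cannot be deduced from the null one and (NEC) alone.

(2) {\em Non-compactness}. De Sitter spacetime is complete and has trapped spheres.

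(3) {\em Energy condition}. The metric $-dt^2+\cosh^2t\,(dx_1^2+dx_2^2+dx_3^2)$ on $\R^4$ is globally hyperbolic and complete, and it has trapped spheres for $t<0$.}
\end{remark}

\section{Horizons of the points at infinity}\label{s6}

\subsection{Alexandrov expansion and closed limits}

Let $P$ be a union of TIPs. By Lemma \ref{lgen}, $H(P)$ is a future horizon in the sense of \cite{CDGH}. Take local coordinates $(t,x)$ in which $\partial_t$ is timelike and future-directed and the slices $\{t={\rm const}\}$ are spacelike. Locally,
\[
P=\{t<h(x)\},\qquad H(P)=\{t=h(x)\},
\]
where $h$ is semiconvex \cite[Th. 2.2]{CDGH}. So, at almost every point $p\in H(P)$, the function $h$ has a second order Taylor polynomial $h_2$; these are the {\em Alexandrov points}. At such a point, put $F=h_2-t$. The vector $\nabla F(p)$ is null and future-directed, and it is tangent to the generator through $p$. The {\em Alexandrov expansion} $\theta_{\rm Al}(p)$ is the trace of the Hessian of $F$ on the spacelike subspace $\ker dF_p\cap\ker dt_p$. We use the following case of \cite[Th. 6.1]{CDGH}, which assumes no completeness.

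\begin{theorem}[Chru\'sciel, Delay, Galloway, Howard]\label{tcdgh}
Let $H$ be a future horizon with $\theta_{\rm Al}\geq0$ almost everywhere. Let $\Sigma_1,\Sigma_2$ be smooth spacelike achronal hypersurfaces such that the sets $S_i=H\cap\Sigma_i$ are disjoint and $S_1\subset J^-(S_2)$. Then ${\rm Area}(S_1)\leq{\rm Area}(S_2)$.
\end{theorem}

For the third point of Theorem \ref{tB} we use the topology of Hausdorff closed limits, which was applied to c-boundaries and black holes by Costa e Silva, Flores and Herrera \cite{CFH}. It plays here the role of the pointwise (Gromov) topology on Busemann functions in \cite{FHS}.

\begin{definition}\label{dclt}
The {\em closed limit topology} on $\hat\partial V$ is generated by the sets $\{P:\overline P\cap O\neq\emptyset\}$, with $O\subset V$ open, and $\{P:\overline P\cap G=\emptyset\}$, with $G\subset V$ compact.
\end{definition}

\subsection{Proof of Theorem \ref{tB}}

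{\em Point 1}. Each $x\in P$ belongs to a TIP at infinity contained in $P$. By Lemma \ref{linf}, $\tau_P\equiv\infty$. So the assertion follows from Corollary \ref{csurf}.

{\em Point 2}. Let $p$ be an Alexandrov point of $H(P)$, with coordinates as above centered at $p$. For $\delta>0$ put $F_\delta=h_2+\delta|x|^2-t$. Near $p$, the set $S_\delta=\{t=0,\ F_\delta=0\}$ is a smooth spacelike submanifold of codimension two. It is disjoint from $P$, because $h\leq h_2+\delta|x|^2$ near the origin.

The field $\nabla F_\delta$ is normal to $S_\delta$ and equals $\nabla F$ at $p$. Hence the expansion of $S_\delta$ along $\nabla F(p)$ is the trace of the Hessian of $F_\delta$ on $T_pS_\delta=\ker dF_p\cap\ker dt_p$. This trace is non-negative by Point 1, and it tends to $\theta_{\rm Al}(p)$ as $\delta\to0$. Thus $\theta_{\rm Al}\geq0$ almost everywhere.

The generators which start at $H(P)\cap\Sigma_1$ are future-inextendible, so they meet $\Sigma_2$. Therefore Theorem \ref{tcdgh} applies.

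{\em Point 3}. Let $P\in{\cal I}$ be disjoint from $S$. If some $p\in S$ belonged to $H(P)$, a generator starting at $p$ would be normal to $S$ with negative expansion, against Point 1. So $\overline P\cap S=\emptyset$. On the other hand, any past set $P$ meets $S$ if and only if $\overline P$ meets $I^+(S)$. Consequently, ${\cal I}$ is the disjoint union of the two relatively open sets
\[
\{P\in{\cal I}:\overline P\cap S=\emptyset\},\qquad\{P\in{\cal I}:\overline P\cap I^+(S)\neq\emptyset\},
\]
and one of them is empty. \cvd

\begin{remark}{\em
(1) Point 2 includes the event horizon defined by a conformal infinity. Suppose that $V$ is the interior of a spacetime with boundary, with metric $\tilde g=\Omega^2g$, and that $\Omega$ is locally Lipschitz and vanishes on a part ${\cal J}^+$ of the boundary. A $\tilde g$-timelike curve in $V$ which is regular up to an endpoint on ${\cal J}^+$ has $g$-length $\int d\tilde\tau/\Omega=\infty$. So the past of ${\cal J}^+$ in $V$ is a union of TIPs at infinity. No completeness or further regularity of ${\cal J}^+$ is required.

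(2) If $V$ is future timelike geodesically complete, then all its TIPs lie at infinity, by Theorem \ref{tray}. In that case, under (NEC), the area law holds for the horizon of every future-inextendible causal curve, even if $V$ is null incomplete.}
\end{remark}

\end{document}
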